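# Counting orbits in arbitrary representations, and Manin's conjecture for linear quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic mean value formulas for representations of connected reductive groups, after removing an explicit thin set. They count integral orbits, with Siegel weights or by height, with a power saving and with no anisotropy, coregularity or cusp hypothesis. They also prove the Manin–Peyre conjecture, over every number field, for every smooth projective variety that is a free quotient of an open subset of a representation. This includes quiver moduli spaces in the coprime case and all del Pezzo surfaces of degree five.

## 1. Introduction

Gorodnik and Paulin [GP] study the average number of integral orbits, counted with Siegel weights, in a family of orbits of a reductive group $L$. They treat families sweeping out a cone over a flag variety, and they assume that $L$ is anisotropic. This makes $L(\mathbb Z)\backslash L(\mathbb R)$ compact and excludes the classical examples, such as Siegel's average of class numbers [Si].

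The difficulty in general is the cusp. We control it for every linear representation. This lets us count both integral orbits and rational orbits, the latter being rational points on a quotient variety.

### 1.1. Rational orbits

Let $k$ be a number field with adele ring $\mathbf A$. Call a smooth projective $k$-variety $X$ of positive dimension a **linear quotient** if there is a $G$-torsor $\pi:U\to X$, where $G$ is a connected reductive $k$-group and $U$ is a $G$-stable open subset of a representation $V$. Put $r=\operatorname{rk}\operatorname{Pic}X$ and
$$\alpha(X)=\frac1{(r-1)!}\int_{\operatorname{Eff}(X)^\vee}e^{\langle K_X,a\rangle}\,da,\qquad \beta(X)=|\operatorname{Br}X/\operatorname{Br}k|,$$
where $da$ gives $\operatorname{Hom}(\operatorname{Pic}X,\mathbb Z)$ covolume one. An adelic metric on $-K_X$ defines a height $\operatorname{Ht}$ and Peyre's Tamagawa measure $\omega$ on $X(\mathbf A)$ [Pe].

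**Theorem 1.** *Let $X$ be a linear quotient. Then $-K_X$ is big, and there is a thin set $Z_X\subset X(k)$ such that, for every adelic metric and every continuous function $f$ on $X(\mathbf A)$,*
$$\lim_{B\to\infty}\frac1{B(\log B)^{r-1}}\sum_{\substack{x\in X(k)\setminus Z_X\\ \operatorname{Ht}(x)\le B}}f(x)=\alpha(X)\beta(X)\int_{X(\mathbf A)^{\operatorname{Br}}}f\,d\omega .$$

This is Manin's conjecture with Peyre's constant, together with equidistribution.

**Corollary 2.** *The conjecture holds over every number field for the following varieties, when they have positive dimension.*

1. *Moduli spaces of $\theta$-stable representations of an acyclic quiver with dimension vector $d$, where $\theta(d)=0$ and $\theta(e)\neq0$ for $0<e<d$.*
2. *Moduli spaces of stable ordered $n$-tuples of points in $\mathbb P^{m-1}$, where $\gcd(m,n)=1$.*
3. *All del Pezzo surfaces of degree five. Here $Z_X$ can be taken to be the set of rational points on the ten lines.*

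**Previous results.** The commutative case of Theorem 1 is the theorem of Batyrev and Tschinkel on toric varieties [BT]. Other general results, such as [FMT, CT, STT, GMO], use a group acting on $X$ with a dense orbit. A linear quotient can have finite automorphism group.

For quintic del Pezzo surfaces the conjecture was known in three cases:

- split surfaces, by de la Bretèche [Br] over $\mathbb Q$ and Bernert–Derenthal [BD] over number fields;
- one non-split surface over $\mathbb Q$, by de la Bretèche–Fouvry [BF];
- blow-ups of $\mathbb P^2_{\mathbb Q}$ in a quartic point with Galois group $A_4$ or $S_4$, by Heath-Brown–Loughran [HL].

To my knowledge no case of Picard rank one was known. With [BT], Corollary 2 settles the conjecture for del Pezzo surfaces of degree at least five.

### 1.2. Integral orbits

Let $L$ be a connected reductive $\mathbb Q$-group with no nontrivial $\mathbb Q$-characters, and let $V$ be any representation of $L$, of dimension $n\ge1$. Let $\Gamma\subset L(\mathbb Q)$ be an arithmetic group preserving a lattice $\Lambda\subset V(\mathbb Q)$. Normalise $dx$ so that $\Lambda$ has covolume one.

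**Theorem 3.** *There are $\delta>0$ and an explicit $L(\mathbb Q)$-stable thin set $Z_0\subset V(\mathbb Q)$ with the following property. Put $\Lambda^*=\Lambda\setminus Z_0$. For Lipschitz functions $f$ supported in a fixed ball, and $T\ge1$,*
$$\int_{\Gamma\backslash L(\mathbb R)}\Big|\,T^{-n}\sum_{v\in\Lambda^*}f(g^{-1}v/T)-\int f\,dx\,\Big|\,dg\ll\|f\|_{\rm Lip}\,T^{-\delta}.$$

**Corollary 4.** *In each of the following statements, $\delta$ is some positive constant.*

(a) *Let $F=(F_1,\dots,F_s)$ be homogeneous invariants whose degrees add up to $d$. Let $\mathcal O\subset V(\mathbb R)$ be an $L(\mathbb R)$-stable open cone on which $F$ is a submersion whose fibres are single orbits. Normalise Haar measures on stabilisers by the fibre measures $dx/dF$, and define the Siegel weight*
$$w(v)=\operatorname{vol}(\Gamma_v\backslash L_v(\mathbb R))/\operatorname{vol}(\Gamma\backslash L(\mathbb R)).$$
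*Then, for every compact box $D\subset F(\mathcal O)$,*
$$\sum_{[v]\in\Gamma\backslash(\Lambda^*\cap\mathcal O),\ F(v/T)\in D}w(v)=\operatorname{vol}(D)\,T^d+O(T^{d-\delta}).$$

(b) *Suppose that the locus $V^{\rm st}$ of points with closed orbit and finite stabiliser is nonempty. Let $\operatorname{ht}=\max|F_i|^{1/\deg F_i}$, where the $F_i$ are homogeneous generators of $\mathbb Q[V]^L$. Then*
$$\sum_{[v]\in\Gamma\backslash(\Lambda^*\cap V^{\rm st}),\ \operatorname{ht}(v)\le T}\frac1{|\Gamma_v|}=c\,T^n+O(T^{n-\delta}),$$
*where $c\in(0,\infty)$ is the orbifold volume of $\Gamma\backslash\{x\in V^{\rm st}(\mathbb R):\operatorname{ht}(x)\le1\}$.*

For binary forms of degree at least two, $Z_0$ is the set of forms with a rational linear factor. Some such set must be removed, since split binary quadratic forms have infinite Siegel weight.

**Previous results.** Counts of type (b) underlie [Bh, BS] and their many successors, where the cusp is handled one representation or family at a time. The framework of Bhargava–Shankar–Wang [BSW] concerns coregular representations and reduces this step to combinatorial conditions that must be verified. Finis and Lapid [FL] prove convergence of zeta integrals for regular prehomogeneous spaces, and determine the first pole for a restricted class.

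We do not treat the nonlinear ambient cones allowed in [GP], and Theorem 1 has no error term.

### 1.3. Method

We attach a fan $\Sigma$ in the Weyl chamber to $(G,V)$. Off a thin set, the mass of the theta series decays exponentially with the distance from $\Sigma$ (§3). In the setting of Theorem 1, $\Sigma$ projects bijectively onto $\operatorname{Eff}(X)^\vee$ (§4). Its cones may run deep into the cusp, but each maximal cone contributes the same density (§§5–6).

Averaging over a fundamental domain follows Siegel and Bhargava. Lemma 5 has antecedents in Belkale–Kumar [BK], and in Finis–Lapid [FL], who build on Yukie's work. The notion of well covering is Ressayre's [Re]. Section 4 adapts the instability theory of Kempf [Ke], Hesselink and Ramanan–Ramanathan. The lifting of Tamagawa measures to torsors follows Salberger [Sal].

### 1.4. Standard facts

A set of rational points is *thin* if it lies in finitely many sets $h(W(k))$, where $W$ is integral and $h$ is either non-dominant or generically finite of degree at least two. An open set is *big* if its complement has codimension at least two. We write $X^*(Q)$ for the group of $k$-characters of $Q$.

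**(F1)** A thin subset of $\mathbb Q^n$ contains $O(T^{n-1/2}\log T)$ integer points of size at most $T$. A thin subset of $k^n$ has null closure in $\mathbf A_f^n$. See [Se, Theorems 3.4.4 and 3.6.2].

**(F2)** A big open subset of affine space is geometrically simply connected, has only constant units, and has $\operatorname{Pic}=0$ and $\operatorname{Br}=\operatorname{Br}k$. For a torsor $W'\to W$ of smooth geometrically integral varieties under a connected linear group $Q$, there is an exact sequence [San, Proposition 6.10]
$$0\to k[W]^\times\to k[W']^\times\to X^*(Q)\to\operatorname{Pic}W\to\operatorname{Pic}W'\to\operatorname{Pic}Q\to\operatorname{Br}W\to\operatorname{Br}W'.$$

**(F3)** For connected linear $Q$, put $\mathfrak a_Q=\operatorname{Hom}(X^*(Q),\mathbb R)$, with measure $da$ normalised by the dual lattice. Define $\ell:Q(\mathbf A)\to\mathfrak a_Q$ by $\chi(\ell(q))=\log|\chi(q)|$. We use the right-invariant Tamagawa measure, with convergence factors from the Artin $L$-function of $X^*(Q_{\bar k})$. The map $\ell$ sends the measure on $Q(k)\backslash Q(\mathbf A)$ to $\tau(Q)\,da$, where
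$$\tau(Q)=|\operatorname{Pic}Q|/|\operatorname{Sha}(Q)|$$
and $\operatorname{Sha}(Q)\subset H^1(k,Q)$ is the set of locally trivial classes. This is [San, Theorem 10.1] with Weil's conjecture, proved by Langlands, Lai, Kottwitz and Chernousov. The unipotent radical affects neither side. Vector groups get the measure for which rational points have covolume one.

**(F4)** Over a field $K$ of characteristic zero, a torsor on $\mathbb A^1_K$ under a connected linear $K$-group has isomorphic fibres at all $K$-points. This follows from [RR] after dividing by the unipotent radical.

## 2. The fan of a representation

Let $G$ be a connected reductive $k$-group and $V$ a representation. Fix a maximal split torus $S$, a maximal $k$-torus $S'\supset S$, and a minimal parabolic $P_0\supset S'$. Put $\mathfrak a=X_*(S)\otimes\mathbb R$. Let $\mathfrak a^+$ be the closed positive chamber and $\operatorname{pr}:\mathfrak a\to\mathfrak a_G$ the projection.

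Fix a rational inner product on $X_*(S'_{\bar k})\otimes\mathbb R$ that is invariant under the Weyl and Galois groups. Let $\kappa=\det_V\in X^*(G)$. We also regard characters as linear forms.

An element $H\in\mathfrak a^+$ gives decompositions by the sign of its eigenvalues:
$$\mathfrak g=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak g_+,\qquad V=V_-\oplus V_0\oplus V_+.$$
Put $V_\ge=V_0\oplus V_+$. Let $P=MN$ be the parabolic with $\operatorname{Lie}M=\mathfrak g_0$ and $\operatorname{Lie}N=\mathfrak g_+$. There is a proper morphism
$$\eta:G\times^PV_\ge\to V,\qquad[g,u]\mapsto gu.$$
The signs of the roots and weights divide $\mathfrak a^+$ into finitely many relatively open rational cones, called *cells*. The objects just defined depend only on the cell of $H$.

Put $2\rho(H)=\operatorname{tr}(H|\mathfrak g_+)$ and
$$\varphi(H)=2\rho(H)+\operatorname{tr}(H|V_-).$$
This function is continuous, and linear on each closed cell. We call $H$:

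- *covering* if $\eta$ is surjective;
- *critical* if it is covering and $\varphi(H)=0$;
- *well covering* if it is critical and $\eta$ is birational.

Let $\Sigma$ be the set of well covering elements.

**Lemma 5.** *If $H$ is covering, then $\varphi(H)\ge0$. Moreover, $H$ is critical if and only if $\xi\mapsto\xi u$ is a bijection $\mathfrak g_-\to V_-$ for some $u\in V_0$. In that case $\eta$ is generically finite, with étale locus $G\times^P(V_0^\circ+V_+)$ for a nonempty $M$-stable open set $V_0^\circ\subset V_0$.*

*Proof.* Let $H$ be covering. By generic smoothness, the map $\mathfrak g_-\to V/V_\ge$, $\xi\mapsto\xi u$, is onto for general $u\in V_\ge$. Choose eigenbases, with eigenvalues $\alpha_i<0$ in the source and $\mu_j$ in the target. The $(j,i)$ entry is linear in the component of $u$ of eigenvalue $\mu_j-\alpha_i$.

A nonzero maximal minor $J(u)$, with column set $I$, is therefore weighted homogeneous of degree $\sum_j\mu_j-\sum_{i\in I}\alpha_i$. All coordinates on $V_\ge$ have nonnegative weight, so
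$$\varphi(H)=\deg J+\sum_{i\notin I}|\alpha_i|\ge0.$$
If equality holds, the matrix is square and $J$ depends only on the $V_0$-component of $u$. Take $V_0^\circ=\{J\ne0\}$.

Conversely, a bijection as in the statement commutes with $H$, so $\varphi(H)=0$. It also makes $\eta$ étale at $[1,u]$, so $\eta$ is surjective. ∎

Thus $\Sigma$ is a union of cells. Define
$$Z_0=\bigcup_\sigma G(k)\,V_\ge(\sigma)(k),$$
where $\sigma$ runs over the cells that are not covering, or are critical with $\deg\eta\ge2$. This set is thin and $G(k)$-stable.

For $H\in\Sigma$, Zariski's main theorem shows that $\eta$ is an isomorphism over the open set
$$V^\circ=G\cdot(V_0^\circ+V_+).$$
This set is big, because a proper birational morphism to a smooth variety is an isomorphism in codimension one on the target.

**Lemma 6.** *The set $\Sigma$ is closed, and $\operatorname{pr}$ is injective on it.*

*Proof.* Let $\sigma'$ be a cell in the closure of a cell $\sigma\subset\Sigma$. Then $P_\sigma\subset P_{\sigma'}$ and $V_\ge(\sigma)\subset V_\ge(\sigma')$, so $\eta_\sigma$ factors through $\eta_{\sigma'}$. Hence $\sigma'$ is covering. It is critical by continuity, and $\deg\eta_{\sigma'}$ divides $\deg\eta_\sigma=1$.

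Now let $H,H'\in\Sigma$ have the same projection. Take a rational point $H_1$ in the cell of $H$. A positive multiple $\lambda$ of $(H_1,\cdot)$ is a dominant $k$-character of $P=P_H$. It is the highest weight of a $k$-representation $W$ with a $P$-stable highest weight line $W_1$.

The equivariant morphism $V^\circ\to G/P\to\mathbb P(W)$ lifts to a polynomial map $F:V\to W$ with no zero on $V^\circ$, since $V^\circ$ is big. The lift is unique up to a scalar. Hence
$$F(gx)=\chi(g)^{-1}gF(x)$$
for some $\chi\in X^*(G)$. For $u\in V_0^\circ$ we have $0\ne F(u)\in W_1$, and so $\lambda(H)=\chi(H)$.

Since $H'$ is covering, $F$ does not vanish identically on $V_\ge(H')$. By equivariance, some weight $\mu$ of $W$ satisfies $\mu(H')\ge\chi(H')$. Therefore
$$\lambda(H')\ge\mu(H')\ge\chi(H')=\chi(H)=\lambda(H).$$
Letting $H_1\to H$ gives $(H,H'-H)\ge0$. By symmetry $(H',H-H')\ge0$. Adding these gives $H=H'$. ∎

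## 3. A uniform bound in the cusp

Let $e^H\in S(k\otimes\mathbb R)$ be the element on which each character $\mu$ takes the value $e^{\mu(H)/[k:\mathbb Q]}$ at every infinite place. Then $\ell(e^H)=\operatorname{pr}H$.

**Proposition 7.** *There is $\delta>0$ such that, for every compact $D\subset V(\mathbf A)$ and all $H\in\mathfrak a^+$,*
$$\#\{v\in V(k)\setminus Z_0:e^{-H}v\in D\}\ll_D e^{\kappa(H)+2\rho(H)-\delta\operatorname{dist}(H,\Sigma)}.$$

*Proof.* Counting in each weight space bounds the left side by
$$O(e^{\operatorname{tr}(H|V_+)})=O(e^{\kappa(H)+2\rho(H)-\varphi(H)}).$$
Suppose that the set contains a point $v$. By the product formula, $\mu(H)\ge-O(1)$ for each weight $\mu$ occurring in $v$. The distance to a polyhedral cone is at most a constant times the largest violation of its defining inequalities. So there is $H'\in\mathfrak a^+$ with $|H-H'|=O(1)$ and $v\in V_\ge(H')$.

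As $v\notin Z_0$, the cell $\sigma'$ of $H'$ is covering. Thus $\varphi$ is linear and nonnegative on $\overline{\sigma'}$. Its zero set there is the closure of a cell $\sigma''$, and
$$\varphi(H')\ge\delta\operatorname{dist}(H',\sigma''),$$
with $\delta$ depending only on $(G,V)$. The cell $\sigma''$ is critical and $v\in V_\ge(\sigma'')$. Using $v\notin Z_0$ again, we get $\sigma''\subset\Sigma$. Hence $\varphi(H)\ge\delta\operatorname{dist}(H,\Sigma)-O(1)$. ∎

Put $G(\mathbf A)_a=\ell^{-1}(a)$ and $[G]_a=G(k)\backslash G(\mathbf A)_a$, with the fibre measures. We use reduction theory [Bo] in the following form. There is a compact $C\subset G(\mathbf A)_0$ such that the sets $e^HC$, $H\in\mathfrak a^+$, cover $G(k)\backslash G(\mathbf A)$. If a function $F\ge0$ on $[G]_a$ is bounded by $m(H)$ on $e^HC$, then, uniformly in $a$,
$$\int_{[G]_a}F\,dg\ll\int_{\mathfrak a^+\cap\operatorname{pr}^{-1}(a)}m(H)e^{-2\rho(H)}\,dH.\tag{1}$$
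This is integration over a Siegel set, whose unipotent part stays bounded under conjugation by $e^{-H}$. The same holds for $\Gamma\backslash L(\mathbb R)$, using sets $\gamma e^HC$ with $\gamma$ in a finite subset of $L(\mathbb Q)$.

**Proof of Theorem 3.** Take $G=L\times\mathbb G_m$, with $\mathbb G_m$ acting by scalars. Write elements of $\mathfrak a$ as $(H,t)$, so that $\operatorname{pr}(H,t)=t$.

The ray $\{(0,t):t\ge0\}$ lies in $\Sigma$. By Lemma 6, the rest of $\Sigma$ is at most one ray, on which $t<0$. Hence
$$\operatorname{dist}((H,\log T),\Sigma)\gg|H|\qquad(T\ge1).$$
Also $\rho(H)\gg|H|$ on the chamber, since $L$ has no nontrivial $\mathbb Q$-characters. By Proposition 7 and (1), the region $|H|>R$ contributes $O(\|f\|_\infty e^{-\delta_1R})$ to the integral, for some $\delta_1>0$.

In the region $|H|\le R$, the operators $g^{\pm1}$ have norm $O(e^{AR})$ for a constant $A$. The Riemann sum over $\Lambda$ then has error $O(\|f\|_{\rm Lip}e^{A'R}T^{-1})$. By (F1), removing $Z_0$ changes it by $O(\|f\|_\infty e^{A'R}T^{-1/3})$. Take $R=\varepsilon\log T$ with $\varepsilon$ small. ∎

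**Proof of Corollary 4.** (a) Choose $f_1\in C_c^\infty(\mathcal O)$ whose fibre integrals equal one over a neighbourhood of $D$. For $\psi$ supported in that neighbourhood, apply Theorem 3 to $f_1\cdot(\psi\circ F)$. Unfolding gives
$$\sum_{[v]}w(v)\,\psi(F(v/T))=T^d\int\psi+O(\|\psi\|_{\rm Lip}T^{d-\delta}).$$
Approximate $1_D$ from above and below at scale $T^{-\delta/2}$.

(b) The vectors of minimal norm in their real orbits form a closed cone. This cone meets $\{\operatorname{ht}=0\}$ only at $0$, since a real vector of height zero has $0$ in the closure of its real orbit [Ke, Corollary 4.3]. Hence $|x|\ll\operatorname{ht}(x)$ on the cone. So every stable real orbit of height at most one meets a fixed ball.

Choose $0\le f_0\in C_c^\infty(V(\mathbb R))$ equal to one on a larger ball. For stable $x$ put
$$I(x)=\int_{L(\mathbb R)}f_0(gx)\,dg.$$
This is finite, since the action on $V^{\rm st}$ is proper, and $I(x)\gg1$ when $\operatorname{ht}(x)\le1$. Let $f=f_0/I$ on stable points of height at most one, and $f=0$ elsewhere. By unfolding, the required count is
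$$\int_{\Gamma\backslash L(\mathbb R)}\sum_{v\in\Lambda^*}f(g^{-1}v/T)\,dg,$$
and $c=\operatorname{vol}(\Gamma\backslash L(\mathbb R))\int f\,dx$.

It remains to smooth $f$. Consider the supremum of $\|g\|$ over pairs $(g,x)$ with $x$ and $gx$ in a fixed closed ball, and $x$ at distance at least $\varepsilon$ from the non-stable locus. It is finite by properness and semialgebraic in $\varepsilon$, so it is $\varepsilon^{-O(1)}$. Hence $|\nabla I(x)|\le\varepsilon^{-O(1)}$ at these points.

Thus $f$ lies between two uniformly bounded functions of Lipschitz norm $\varepsilon^{-O(1)}$ that differ only within $O(\varepsilon)$ of a fixed algebraic hypersurface. Their integrals differ by $O(\varepsilon)$. Apply Theorem 3 with $\varepsilon$ a small negative power of $T$. ∎

## 4. The image of the fan

In §§4–6 we assume that $k[V]^G=k$. Let $\operatorname{Eff}\subset X^*(G)\otimes\mathbb R$ be the cone generated by weights of semi-invariants. These are the characters $\chi$ for which some nonzero polynomial satisfies $f(gx)=\chi(g)f(x)$. Let $\mathcal C\subset\mathfrak a_G$ be the dual cone.

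**Proposition 8.** *The cone $\mathcal C$ has nonempty interior, and $\operatorname{pr}:\Sigma\to\mathcal C$ is a bijection.*

*Proof.* We work with real cocharacters of arbitrary maximal tori of $G_{\bar k}$. The norm extends to them by conjugation and is Galois invariant. The objects $P_H$ and $V_\ge(H)$ are defined as before, and they are unchanged when $H$ is conjugated by $P_H$.

There are finitely many closed sets $G\cdot V_\ge(H)$. Choose $v\in V(k)$ outside all the proper ones, and put
$$\Delta=\{H:v\in V_\ge(H)\}.$$
A real cocharacter is covering exactly when it is conjugate to an element of $\Delta$. The covering cocharacters of a torus form a closed set. So, for $\chi\in X^*(G)\otimes\mathbb R$, the function
$$q_\chi(H)=\chi(H)-\tfrac12|H|^2$$
attains a maximum on $\Delta$.

*Step 1: uniqueness and rationality.* Given two maximisers, conjugate each by its own parabolic into a maximal torus common to both parabolics. Their midpoint then lies in $\Delta$, so they coincide by strict concavity. Thus all maximisers are conjugate and have the same parabolic. Each maximal torus of that parabolic contains exactly one.

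The parabolic is therefore defined over $k$. After translating $v$ by $G(k)$, we may assume that it contains $P_0$. The maximiser $H_\chi$ in $S'$ is Galois fixed, so it lies in $\mathfrak a^+$. It is the unique maximiser of $q_\chi$ among covering elements of $\mathfrak a^+$.

*Step 2: $H=H_\chi$ lies in $\Sigma$.* Maximality along the ray through $H$ gives $\chi(H)=|H|^2$. Let $u$ be the $V_0$-component of $v$. Let $A\subset S$ be the smallest torus having $H$ as a real cocharacter. It fixes $u$, so it acts on the projective fibre $\eta^{-1}(u)\subset G/P$.

Let $gP$ be an $A$-fixed point of this fibre. We can choose $g$ so that $H'=gHg^{-1}$ belongs to a maximal torus containing $A$. Since $u\in V_\ge(H')$, we have $H+\varepsilon H'\in\Delta$ for small $\varepsilon>0$. Maximality gives
$$(H,H')\ge\chi(H')=\chi(H)=|H|^2.$$
As $|H'|=|H|$, we get $H'=H$, and so $gP=P$.

The closure of a nontrivial torus orbit in $G/P$ has at least two fixed points. Hence $\eta^{-1}(u)$ is a single point.

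If $\xi\in\mathfrak g_-$ kills $u$, then $\exp(\xi)P$ lies in this fibre, so $\xi=0$. Thus $\xi\mapsto\xi u$ is an injection $\mathfrak g_-\to V_-$. It is a bijection because $H$ is covering. So $H$ is critical, and the proper map $\eta$ is étale at the only point above $u$. Its degree is therefore one.

*Step 3: the convex hull of $\operatorname{pr}\Sigma$ is $\mathcal C$.* A nonzero semi-invariant of weight $\chi$ is nonzero on $V_\ge(H)$ for every covering $H$. This forces $\chi(H)\ge0$.

Conversely, let $\chi\in X^*(G)$ be nonnegative on $\Sigma$. By Step 2 the maximum of $q_{-\chi}$ is zero, so $\chi\ge0$ on $\Delta$. By the Hilbert–Mumford criterion [Ki, Proposition 2.5], a positive multiple of $\chi$ is the weight of a semi-invariant that does not vanish at $v$.

Hence $\operatorname{Eff}$ is dual to the rational polyhedral cone generated by $\operatorname{pr}\Sigma$. It contains no line because $k[V]^G=k$. So $\mathcal C$ has nonempty interior.

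*Step 4: surjectivity.* Put $\Psi(\chi)=\max_\Sigma q_\chi$. This function is nonnegative, convex and homogeneous of degree two. Since the maximiser is unique, $\Psi$ is differentiable, with gradient $\operatorname{pr}H_\chi$.

Let $a$ lie in the interior of $\mathcal C$. If $\chi\neq0$ and $\Psi(\chi)=0$, then $\chi\le0$ on $\mathcal C$, so $\chi(a)<0$. By compactness of the unit sphere, $\Psi(\chi)-\chi(a)\to\infty$ as $\chi\to\infty$. At a minimum of this function we have $a=\operatorname{pr}H_\chi$.

Finally, $\operatorname{pr}\Sigma$ is a finite union of closed polyhedral cones, so it equals $\mathcal C$. Injectivity is Lemma 6. ∎

The inverse $s:\mathcal C\to\Sigma$ is linear on each of finitely many closed cones covering $\mathcal C$, so it is Lipschitz. Extend it to $\mathfrak a_G$ by first projecting to the nearest point of $\mathcal C$. Then
$$\operatorname{dist}(H,\Sigma)\gg\operatorname{dist}(a,\mathcal C)+|H-s(a)|\qquad\text{when }\operatorname{pr}H=a.\tag{2}$$

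## 5. Maximal cells

Call a cell $\sigma\subset\Sigma$ *maximal* if $\dim\sigma=\dim\mathfrak a_G$. The projections of the maximal cells cover $\mathcal C$ outside finitely many hyperplanes. Fix a maximal cell $\sigma$.

**Lemma 9.** *The group $M$ has an open orbit $\Omega\subset V_0^\circ$, and $V^\sigma=G\cdot(\Omega+V_+)$ is a big open subset of $V$.*

*Proof.* Suppose that $D\subset V_0^\circ$ is a nonempty $M$-stable hypersurface defined over $k$. Then $G\cdot(D+V_+)$ is a hypersurface in $V^\circ$. Its closure is cut out by a semi-invariant $f$, of weight $\chi$ say.

Since $f$ is nonzero on $V_0^\circ\setminus D$, the character $\chi$ vanishes on $\sigma$. As $\operatorname{pr}\sigma$ is open, $\chi=0$. So $f$ is invariant and hence constant, a contradiction.

A nonconstant element of $k(V_0)^M$ would supply such hypersurfaces as level sets. Thus $k(V_0)^M=k$, and Rosenlicht's theorem gives an open orbit $\Omega$. Its complement in $V_0^\circ$ has no divisorial component. So $V^\sigma$ is big in $V^\circ$, and hence in $V$. ∎

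Choose $u\in\Omega(k)$, and put $Y=u+V_+$ and $Q=M_uN$. Then $V^\sigma\cong G\times^QY$. Equivalently,
$$\varpi:G\times Y\to V^\sigma,\qquad(g,y)\mapsto g^{-1}y,$$
is a torsor for the action $q(g,y)=(qg,qy)$ of $Q$.

**Lemma 10.** *The group $Q$ is connected, restriction identifies $X^*(G_{\bar k})$ with $X^*(Q_{\bar k})$, and $\tau(Q)=\tau(G)$. The map $\varpi$ is onto on rational points and on adelic points.*

*Proof.* The quotient of $G\times Y$ by the identity component of $Q$ is a geometrically connected finite étale cover of $V^\sigma$. So $Q$ is connected, by (F2). The exact sequence in (F2), over $\bar k$ and over $k$, gives the statement on characters and an isomorphism $\operatorname{Pic}G\cong\operatorname{Pic}Q$.

We claim that $H^1(K,Q)\to H^1(K,G)$ is bijective for every field $K\supset k$. Twist by a class $c\in H^1(K,G)$. The classes above $c$ are those of the $Q$-torsors attached to $K$-points of ${}_c(G/Q)$. Every such point lifts to ${}_cV^\sigma(K)$, since the fibres are affine spaces.

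Now ${}_cV^\sigma$ is big in the vector space ${}_cV$. It therefore has $K$-points, and any two are joined by a chain of two affine lines contained in it. By (F4), exactly one class lies above $c$. This proves the claim.

It follows that $|\operatorname{Sha}(Q)|=|\operatorname{Sha}(G)|$, so $\tau(Q)=\tau(G)$. Taking $c$ trivial shows that $\varpi$ is onto on $K$-points. Lang's theorem and Hensel's lemma give surjectivity on integral points at almost all places. ∎

Define the $G(k)$-stable thin set
$$Z=Z_0\cup\bigcup_{\sigma'\text{ maximal}}(V\setminus V^{\sigma'})(k).$$
We need two facts about restriction to $Y$.

First, if $W\subset V$ is closed and $G$-stable, then $\varpi^{-1}W=G\times(W\cap Y)$. So the codimension of $W\cap Y$ in $Y$ is at least that of $W$ in $V$.

Second, let $\eta'$ be one of the covers of degree at least two defining $Z_0$. Its pullback along $\varpi$ is $G\times\eta'^{-1}(Y)$. This is a torsor under the connected group $Q$ over a smooth integral variety, so it is integral. Thus $\eta'^{-1}(Y)\to Y$ is an integral cover of the same degree. Together these facts show that **$Z\cap Y(k)$ is thin in $Y$.**

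## 6. The adelic mean value theorem

We first record a form of Ekedahl's sieve [Ek].

**Lemma 11.** *Let $Y'\subset\mathbb A^m_k$ be big and open, and let $Z'\subset k^m$ be thin. Let $D_t=\operatorname{diag}(e^{-c_it})$, with all $c_i>0$, act at the infinite places and preserve $Y'(\mathbf A)$. As $t\to\infty$, the measures*
$$|\det D_t|_{\mathbf A}\sum_{y\in Y'(k)\setminus Z'}\delta_{D_ty}$$
*converge to $dy$ against all functions in $C_c(Y'(\mathbf A))$.*

*Proof.* For functions in $C_c(\mathbf A^m)$ this is convergence of Riemann sums, since thin sets are negligible by (F1). By uniform approximation, it remains to impose $y\bmod\mathfrak p\notin W$ at all large primes, where $W$ is an integral model of the complement of $Y'$.

After clearing a fixed denominator, we are counting in boxes in $O_k^m$ whose sides lie between $T$ and $T^A$, with $A$ fixed and $T\to\infty$. It suffices to show that the proportion of points reducing into $W$ at some prime of norm greater than $R$ is $O(1/R)+o(1)$.

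A prime with $R<\mathrm N\mathfrak p\le T$ contributes $O(\mathrm N\mathfrak p^{-2})$. These terms sum to $O(1/R)$.

We show by induction on $m$ that the primes with $\mathrm N\mathfrak p>T$ contribute $o(1)$. If $m\le1$, then $W_k$ is empty and this is clear. Otherwise write $y=(y',y_m)$. The ideal of $W$ contains a nonzero polynomial $h(y')$.

Fix equations for $W$, and let $W'\subset\mathbb A^{m-1}$ be defined by all their coefficients as polynomials in $y_m$. Then $W'_k$ has codimension at least two. By induction we may discard the points for which $y'$ reduces into $W'$ at a prime of norm greater than $T$. We may also discard those with $h(y')=0$.

For each remaining $y'$, only $O(1)$ primes of norm greater than $T$ divide $h(y')$. For each of them, $y_m$ must lie in $O(1)$ residue classes. Each class has proportion $O(T^{-1/[k:\mathbb Q]})$. ∎

For a bounded, compactly supported Borel function $\Phi$ on $V(\mathbf A)$, put
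$$\Theta_a(\Phi)=e^{-\kappa(a)}\int_{[G]_a}\sum_{v\in V(k)\setminus Z}\Phi(g^{-1}v)\,dg.$$

**Theorem 12.** *Assume that $k[V]^G=k$.*

(i) *There is $\delta>0$ such that $|\Theta_a(\Phi)|\ll\|\Phi\|_\infty e^{-\delta\operatorname{dist}(a,\mathcal C)}$, uniformly for $\Phi$ supported in a fixed compact set.*

(ii) *Let $U\subset V$ be big, open and $G$-stable, and let $\Phi\in C_c(U(\mathbf A))$ be extended by zero. If $b$ lies in the projection of a maximal cell, then*
$$\lim_{t\to\infty}\Theta_{tb}(\Phi)=\tau(G)\int_{V(\mathbf A)}\Phi\,dx.$$

*Proof.* Part (i) follows from Proposition 7, (1) and (2). The same estimates show more. For each $\varepsilon>0$ there is a compact $C_\varepsilon\subset G(\mathbf A)_0$ such that, for all $a\in\mathcal C$,
$$\text{the points }g\notin G(k)e^{s(a)}C_\varepsilon\text{ contribute at most }\varepsilon\text{ to }\Theta_a(|\Phi|).\tag{3}$$

For (ii), assume $\Phi\ge0$. Let $\sigma$ be the maximal cell containing $s(b)$, and put $a=tb$ and $H=s(a)$. We use the notation of §5.

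*Unfolding.* By Lemma 10,
$$\Theta_a(\Phi)=e^{-\kappa(a)}\int_{Q(k)\backslash G(\mathbf A)_a}\sum_{y\in Y(k)\setminus Z}\Phi(g^{-1}y)\,dg.$$
Write $g=ne^Hh$, with $n\in N(k)\backslash N(\mathbf A)$ and $h$ in
$$\mathcal Y=M_u(k)N(\mathbf A)\backslash G(\mathbf A)_0.$$
Then $dg=e^{-2\rho(H)}\,dn\,dh$. Since $\varphi(H)=0$, we have $\kappa(H)+2\rho(H)=\operatorname{tr}(H|V_+)$. Hence $\Theta_a(\Phi)=\int_{\mathcal Y}I_t(h)\,dh$, where
$$I_t(h)=e^{-\operatorname{tr}(H|V_+)}\int_{N(k)\backslash N(\mathbf A)}\sum_{y\in Y(k)\setminus Z}\Phi(h^{-1}e^{-H}n^{-1}y)\,dn.$$

*Convergence on compact sets.* Let $n$ range over a relatively compact fundamental domain. The elements $e^{-H}n^{-1}e^H$ stay in a compact subset of $N(\mathbf A)$, and they preserve $Y(\mathbf A)$ and its measure. The element $e^{-H}$ fixes $u$ and contracts $V_+$.

By §5, the set $U\cap Y$ is big in $Y$ and $Z\cap Y(k)$ is thin. So Lemma 11 gives, uniformly for $h$ in compact sets,
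$$I_t(h)\to I(h):=\int_{Y(\mathbf A)}\Phi(h^{-1}y)\,dy.$$

*No mass escapes.* Suppose that $g\in e^HC_\varepsilon$, $v\notin Z$ and $\Phi(g^{-1}v)\ne0$. Then $e^{-H}v$ lies in a fixed compact set. For large $t$ this forces $v\in V_\ge$. Moreover, the component $v_0\in V_0(k)$ lies in a finite set independent of $t$.

Write $v=\gamma^{-1}y$ with $\gamma\in G(k)$ and $y\in Y(k)$. Since $\eta$ is an isomorphism over $V^\sigma$, we have $\gamma\in P(k)$. Thus $v_0\in M(k)u$. So some $m$ in a fixed finite subset of $M(k)$ satisfies
$$mv\in Y(k),\qquad mg\in e^HmC_\varepsilon.$$
The $h$-coordinate of this pair lies in a fixed compact set $\mathcal K\subset\mathcal Y$. By (3), $\int_{\mathcal Y\setminus\mathcal K}I_t\le\varepsilon$ for large $t$. Fatou's lemma gives the same bound for $I$. Hence $\Theta_{tb}(\Phi)\to\int_{\mathcal Y}I$.

*The value of the limit.* The span of $\sigma$ maps onto $\mathfrak a_G$. The same change of variables, with $H$ in this span and the subspaces attached to $\sigma$, gives
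$$e^{-\kappa(a)}\int_{Q(k)\backslash G(\mathbf A)_a}\int_{Y(\mathbf A)}\Phi(g^{-1}y)\,dy\,dg=\int_{\mathcal Y}I$$
for every $a\in\mathfrak a_G$. Choose $\psi\in C_c(\mathfrak a_G)$ with integral one. Then
$$\int_{\mathcal Y}I=\int_{Q(k)\backslash(G\times Y)(\mathbf A)}\psi(\ell(g))\,\Phi(g^{-1}y)\,|\kappa(g)|^{-1}\,dg\,dy.\tag{4}$$

Compare two algebraic volume forms on $G\times Y$. One is $\kappa(g)^{-1}dg\,dy$. The other is $\varpi^*dx$ times the right-invariant form of $Q$ along the fibres. Both are nowhere zero and invariant under right translation by $G$. Their ratio is a unit on the affine space $Y$, so it is a constant in $k^\times$.

The convergence factors for $G$ and $Q$ agree by Lemma 10. By the product formula, the two forms define the same adelic measure. Integrating (4) along the fibres of $\varpi$ gives
$$\int_{\mathcal Y}I=\tau(Q)\int_{V^\sigma(\mathbf A)}\Phi\,dx.$$
Finally, $\tau(Q)=\tau(G)$. The set $V^\sigma(\mathbf A)$ has full measure in $V(\mathbf A)$ by Borel–Cantelli, since its local densities are $1-O(\mathrm N\mathfrak p^{-2})$. ∎

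## 7. Proof of Theorem 1

**Step 1: we may assume that $U$ is big.** Remove from $V$ the divisorial components of $V\setminus U$. This leaves a smooth affine $G$-variety $V'$ with $k[V']^G=k$. Its unique closed orbit has a $k$-point $x$, obtained as the limit of a rational point under a $k$-cocharacter [Ke, Corollary 4.3].

The stabiliser $G_x$ is reductive. Choose a $G_x$-stable complement $W$ to $\mathfrak gx$ in $V$. By Luna's slice theorem [Lu], there is a saturated affine open neighbourhood $W'$ of $x$ in $x+W$ such that $G\times^{G_x}W'\to V'$ is the base change of an étale map $W'/\!/G_x\to V'/\!/G$.

The target of this étale map is a point and its source is geometrically irreducible. So the source is a point too. Thus $W'=x+W$ and $V'\cong G\times^{G_x}W$.

Now $U\cap(x+W)$ is big in $x+W$ and is a $G_x$-torsor over $X$. The group $G_x$ is connected, because the unirational smooth projective variety $X$ is geometrically simply connected. Replace $(G,V)$ by $(G_x,W)$.

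**Step 2: geometry and measures.** We have $k[V]^G=k$. By (F2), $X^*(G)\cong\operatorname{Pic}X$, and likewise over $\bar k$. We normalise this isomorphism so that sections are semi-invariants. Then $\mathcal C=\operatorname{Eff}(X)^\vee$.

Fix generators of $\det V$ and $\det\mathfrak g$. For $x\in U$, the sequence
$$0\to\mathfrak g\to V\to T_{\pi(x)}X\to0$$
gives a generator $\epsilon(x)$ of $\det T_{\pi(x)}X$, with $\epsilon(gx)=\kappa(g)^{-1}\epsilon(x)$. Hence $-K_X=\kappa$.

For $x\in U(\mathbf A)$ put $\operatorname{Ht}(x)=\prod_\nu\|\epsilon(x_\nu)\|_\nu^{-1}$. This function is continuous and satisfies $\operatorname{Ht}(gx)=|\kappa(g)|\operatorname{Ht}(x)$. On $U(k)$ it is the height of $\pi(x)$.

By the definition of Peyre's local measure, $\|\epsilon(x)\|_\nu\,dx$ disintegrates along $\pi$ as $dg\,d\omega_\nu$. The convergence factors for $G$ and $X$ are mutually inverse. Hence
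$$\int_{U(\mathbf A)}\frac{\Phi(x)}{\operatorname{Ht}(x)}\,dx=\int_{\pi(U(\mathbf A))}\int_{G(\mathbf A)}\Phi(g^{-1}x)\,dg\,d\omega.\tag{5}$$

**Step 3: $\kappa>0$ on $\mathcal C\setminus\{0\}$.** It suffices to treat nonzero rational $H\in\Sigma$, viewed in $\operatorname{Lie}S$. As $H$ is covering, $V_\ge$ meets $U$. So the map
$$\mathfrak g_+\oplus kH\to V_+,\qquad\xi\mapsto\xi y,$$
is injective for general $y\in V_\ge$. As in Lemma 5, a nonzero maximal minor is weighted homogeneous of degree at most $\operatorname{tr}(H|V_+)-2\rho(H)=\kappa(H)$. Its degree is positive, because the column of $H$ involves only coordinates of positive weight. Thus $\kappa(H)>0$, and $-K_X$ is big.

**Step 4: counting on one torsor.** The set $\pi(U(k)\cap Z)$ is thin, because the equivariant closed sets and covers defining $Z$ descend along $\pi$.

Each $\pi(U(k_\nu))$ is open and closed in $X(k_\nu)$. It is all of $X(k_\nu)$ for almost all $\nu$, by properness and Lang's theorem. So, for continuous $f\ge0$, there is $0\le\Phi\in C_c(U(\mathbf A))$ with
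$$\int_{G(\mathbf A)}\Phi(g^{-1}x)\,dg=f(\pi(x))\qquad(x\in U(\mathbf A)).$$

Let $\psi\in C_c(0,\infty)$ and put $\Phi_t=\Phi\cdot\psi(e^t\operatorname{Ht})$. This vanishes for $t$ outside a bounded interval. Unfolding gives
$$N_\psi(B):=\sum_{x\in\pi(U(k)\setminus Z)}f(x)\,\psi\Big(\frac{\operatorname{Ht}(x)}B\Big)=\int_{\mathfrak a_G}e^{\kappa(a)}\,\Theta_a(\Phi_{\kappa(a)-\log B})\,da.$$
Write $a=(t+\log B)b$ with $\kappa(b)=1$, and put $db=da/d\kappa$. For large $B$,
$$N_\psi(B)=B\int e^t(t+\log B)^{r-1}\int_{\kappa(b)=1}\Theta_{(t+\log B)b}(\Phi_t)\,db\,dt.$$

By Theorem 12, the inner integrand tends to $\tau(G)1_{\mathcal C}(b)\int\Phi_t$ for almost all $b$. It is $O(e^{-\delta\operatorname{dist}(b,\mathcal C)})$, which is integrable by Step 3. The volume of $\mathcal C\cap\{\kappa=1\}$ is $\alpha(X)$. Dominated convergence and (5) give
$$\frac{N_\psi(B)}{B(\log B)^{r-1}}\longrightarrow\alpha(X)\,\tau(G)\int_0^\infty\psi\cdot\int_{\pi(U(\mathbf A))}f\,d\omega.\tag{6}$$

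The same unfolding and Theorem 12(i) show that $\pi(U(k)\setminus Z)$ has finitely many points of bounded height. Approximating $1_{(1/2,1]}$ from both sides and summing dyadically, we obtain (6) for $\psi=1_{(0,1]}$.

**Step 5: summing over twists.** For $c\in H^1(k,G)$, the twisted torsor $\pi_c:U_c\to X$ has group $G_c$, and $U_c$ is big in a representation $V_c$. We have
$$X(k)=\bigsqcup_c\pi_c(U_c(k)).$$
Each $U_c$ has a rational point. So $c$ is trivial at every place where $\pi(U(k_\nu))=X(k_\nu)$. By Borel–Serre [BoS], only finitely many classes are trivial outside a fixed finite set of places. Thus $H^1(k,G)$ is finite.

Let $Z_X$ be the union of the thin sets from Step 4 for all the twists. Summing (6) gives the limit $\alpha(X)\int fm\,d\omega$, where
$$m(x)=\sum_{c\in E(x)}\tau(G_c),\qquad E(x)=\{c:x\in\pi_c(U_c(\mathbf A))\}.$$

If $c\in E(x)$, then $E(x)$ consists of the classes locally equal to $c$. So $|E(x)|=|\operatorname{Sha}(G_c)|$. By (F2), $\operatorname{Pic}G_c\cong\operatorname{Br}X/\operatorname{Br}k$. Hence (F3) gives $m(x)=\beta(X)$ whenever $E(x)$ is nonempty.

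If $E(x)$ is nonempty, then $x\in X(\mathbf A)^{\operatorname{Br}}$, since $\operatorname{Br}U_c=\operatorname{Br}k$. Conversely, Harari's theorem [Ha, Théorème 2] says that a point of $X(\mathbf A)^{\operatorname{Br}}$ lifts to some twist of any torsor under a connected linear group. So $m=\beta(X)1_{X(\mathbf A)^{\operatorname{Br}}}$. This proves Theorem 1. ∎

## 8. Proof of Corollary 2

In case (1), take $G=(\prod_i\mathrm{GL}_{d_i})/\mathbb G_m$. Semistable representations are stable, $G$ acts freely on them, and the quotient is projective [Ki]. The quotient map is a torsor by Luna's theorem.

The same reasoning gives (2), with $(\mathrm{GL}_m\times\mathbb G_m^n)/\mathbb G_m$ acting on $(k^m)^n$.

For (3), the case $(m,n)=(2,5)$ is the split quintic del Pezzo surface. Its automorphism group is $S_5$, acting by permutation of the points. So every quintic del Pezzo surface is its twist by an étale algebra $\mathcal E$ of degree five [Sk, §3.1]. It is therefore a linear quotient, with
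$$G=(\mathrm{GL}_2\times R_{\mathcal E/k}\mathbb G_m)/\mathbb G_m,\qquad V=k^2\otimes\mathcal E.$$

It remains to identify the exceptional set. For a critical cell, $\dim V_-=\dim G/P\le1$. Geometrically, either $V_\ge=V$, or $V_\ge$ requires one of the five vectors to lie on a fixed line. In both cases $\eta$ is birational. This also holds for every twist, so $Z_X$ is not Zariski dense.

Proper closed subsets are $\omega$-null. By Theorem 1 we may therefore enlarge $Z_X$ to the rational points of a finite union of curves containing the ten lines. A geometrically integral curve of anticanonical degree $e$ has $O(B^{2/e})$ points of height at most $B$. Other integral curves have finitely many rational points.

If $r\ge2$, the curves other than lines contribute $O(B)$, which is negligible. If $r=1$, then $\operatorname{Pic}X=\mathbb ZK_X$ because $K_X^2=5$. So $e\ge5$, and the contribution is again negligible. ∎

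**Example.** For the split surface, write the weights of $V$ as $x_i\pm h$, with $h\ge0$. Then $\kappa=2\sum x_i$ and $da=2\,dx$. The fan consists of the central cone $\{h=0,\ x_i\ge0\}$ and the five cones $\{x_i=-h,\ x_j\ge h\text{ for }j\ne i\}$. Integrating $e^{-\kappa}$ gives
$$\alpha(X)=\frac1{4!}\Big(\frac1{16}+\frac5{48}\Big)=\frac1{144},$$
which is the known value [Br]. Five eighths of the main term comes from the cusp.

## References

- [BD] C. Bernert, U. Derenthal, *Points of bounded height on quintic del Pezzo surfaces over number fields*, Adv. Math. 482 (2025).
- [BF] R. de la Bretèche, É. Fouvry, *L'éclaté du plan projectif en quatre points dont deux conjugués*, J. reine angew. Math. 576 (2004).
- [Bh] M. Bhargava, *The density of discriminants of quartic rings and fields*, Ann. of Math. 162 (2005).
- [BK] P. Belkale, S. Kumar, *Eigenvalue problem and a new product in cohomology of flag varieties*, Invent. Math. 166 (2006).
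- [Bo] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969; *Some finiteness properties of adele groups over number fields*, Publ. Math. IHÉS 16 (1963).
- [BoS] A. Borel, J.-P. Serre, *Théorèmes de finitude en cohomologie galoisienne*, Comment. Math. Helv. 39 (1964).
- [Br] R. de la Bretèche, *Nombre de points de hauteur bornée sur les surfaces de del Pezzo de degré 5*, Duke Math. J. 113 (2002).
- [BS] M. Bhargava, A. Shankar, *Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves*, Ann. of Math. 181 (2015).
- [BSW] M. Bhargava, A. Shankar, X. Wang, *Geometry-of-numbers methods over global fields II: Coregular representations*, arXiv:2604.16978.
- [BT] V. Batyrev, Yu. Tschinkel, *Manin's conjecture for toric varieties*, J. Algebraic Geom. 7 (1998).
- [CT] A. Chambert-Loir, Yu. Tschinkel, *On the distribution of points of bounded height on equivariant compactifications of vector groups*, Invent. Math. 148 (2002).
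- [Ek] T. Ekedahl, *An infinite version of the Chinese remainder theorem*, Comment. Math. Univ. St. Pauli 40 (1991).
- [FL] T. Finis, E. Lapid, *On the convergence of zeta functions of prehomogeneous vector spaces*, arXiv:2405.04153.
- [FMT] J. Franke, Yu. Manin, Yu. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. 95 (1989).
- [GMO] A. Gorodnik, F. Maucourant, H. Oh, *Manin's and Peyre's conjectures on rational points and adelic mixing*, Ann. Sci. ÉNS 41 (2008).
- [GP] A. Gorodnik, F. Paulin, *Counting orbits of integral points in families of affine homogeneous varieties and diagonal flows*, arXiv preprint, 2011.
- [Ha] D. Harari, *Groupes algébriques et points rationnels*, Math. Ann. 322 (2002).
- [HL] D. R. Heath-Brown, D. Loughran, *Manin's conjecture for quintic del Pezzo surfaces with a conic bundle structure*, arXiv:2506.02829.
- [Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).
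- [Ki] A. King, *Moduli of representations of finite dimensional algebras*, Quart. J. Math. 45 (1994).
- [Lu] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).
- [Pe] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. 79 (1995).
- [Re] N. Ressayre, *Geometric invariant theory and the generalized eigenvalue problem*, Invent. Math. 180 (2010).
- [RR] M. S. Raghunathan, A. Ramanathan, *Principal bundles on the affine line*, Proc. Indian Acad. Sci. 93 (1984).
- [Sal] P. Salberger, *Tamagawa measures on universal torsors and points of bounded height on Fano varieties*, Astérisque 251 (1998).
- [San] J.-J. Sansuc, *Groupe de Brauer et arithmétique des groupes algébriques linéaires sur un corps de nombres*, J. reine angew. Math. 327 (1981).
- [Se] J.-P. Serre, *Topics in Galois Theory*, Jones and Bartlett, 1992.
- [Si] C. L. Siegel, *The average measure of quadratic forms with given determinant and signature*, Ann. of Math. 45 (1944).
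- [Sk] A. Skorobogatov, *Torsors and Rational Points*, Cambridge University Press, 2001.
- [STT] J. Shalika, R. Takloo-Bighash, Yu. Tschinkel, *Rational points on compactifications of semi-simple groups*, J. Amer. Math. Soc. 20 (2007).
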